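# A short proof of the Hall ray for Lagrange spectra in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheung, Wang and Zhang proved that the Lagrange spectrum of planar vectors contains a Hall ray for every norm. We give a short proof using one invariant torus, a connectedness argument and Baire's theorem. The same proof works for $m\times n$ matrices whenever $m+n\ge3$, for arbitrary norms and height functions.

## 1. Introduction

Fix norms on $\mathbb R^m$ and $\mathbb R^n$. The *Lagrange constant* of a real $m\times n$ matrix $x$ is
$$\lambda(x)=\liminf_{q\in\mathbb Z^n,\ \|q\|\to\infty}\ \|q\|^n\min_{p\in\mathbb Z^m}\|xq-p\|^m .$$
A *Hall ray* is an interval $(0,\lambda_0)$ of values of $\lambda$, that is, a ray of values of $1/\lambda$.

**Previous results.** Hall [H] found such a ray for $m=n=1$. For $n=1$, Akhunzhanov and Moshchevitin [AM], Akhunzhanov [A] and Ward [W] found values of $\lambda$ in thin windows near $0$. Ward also deduced from Hall's theorem a ray for $m=n$ with supremum norms. Kleinbock [K] proved that for $m+n\ge3$ the values of $\lambda$ are dense in $[0,\sup\lambda]$.

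Cheung, Wang and Zhang [CWZ, Theorem 1.2] proved that there is a Hall ray for $(m,n)=(2,1)$ and every norm. They left higher dimensions open, noting that their method does not directly generalize. To my knowledge, theirs is the only previous proof of the planar theorem.

**Theorem 1.** *Let $m+n\ge3$ and fix any norms on $\mathbb R^m$ and $\mathbb R^n$. There is $\lambda_0>0$ such that $\lambda$ takes each value in $(0,\lambda_0)$ uncountably often in every nonempty open set of matrices.*

*In particular, for every norm on $\mathbb R^2$ there is $\rho_0>0$ such that each $\rho\in(0,\rho_0)$ equals $\liminf_{q\to\infty}q^{1/2}\min_{p\in\mathbb Z^2}\|qx-p\|$ for some $x\in\mathbb R^2\setminus\mathbb Q^2$.*

We deduce this from a dynamical statement. Put $N=m+n$ and $G=\mathrm{SL}_N(\mathbb R)$, and let $X=G/\mathrm{SL}_N(\mathbb Z)$ be the space of unimodular lattices. Put
$$g_t=\begin{pmatrix}e^{nt}I_m&0\\0&e^{-mt}I_n\end{pmatrix},\qquad u(x)=\begin{pmatrix}I_m&x\\0&I_n\end{pmatrix}.$$

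**Theorem 2.** *Let $N\ge3$ and let $F:X\to[0,\infty)$ be continuous and proper. There is $T$ such that, for every $c>T$ and every $\Lambda\in X$, each nonempty open set of matrices contains uncountably many $x$ with*
$$\limsup_{t\to\infty}F(g_tu(x)\Lambda)=c.$$

**What is new.** For $(m,n)=(2,1)$ and $\Lambda=\mathbb Z^3$, these theorems contain Theorem 1.2, Theorem 1.4 and Proposition 6.1 of [CWZ], up to the order of the coordinates and the sign of $x$. In this case the contribution is the proof.

The proof in [CWZ] builds an explicit horseshoe, estimates an $\mathrm{SL}_2(\mathbb R)$-cocycle over it, and checks numerically that a limit matrix is not orthogonal. It then computes Hausdorff limits of a family of tori and concatenates words with summable errors. None of these steps is needed here, and we use no result of [CWZ], [K] or [W]. For the other pairs $(m,n)$, the theorems appear to be new, apart from the ray in Ward's special case.

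**Idea of the proof.** A totally real field gives a torus in $X$ on which $g_t$ is minimal. This torus is invariant under a connected diagonal group $D$ larger than $\{g_t\}$. Consider orbits that leave the torus and settle on a nearby translate of it. If the heights of these excursions had a gap at a high level, the closure of the excursions below the gap would be compact and $D$-invariant. A short argument with units rules this out. So there are excursions of height just below any large $c$, and Baire's theorem strings them together.

**Sources of ideas.** Lemma 1(b) adapts the isolation argument of Cassels and Swinnerton-Dyer [CS]; see also [LW]. Varying heights along the centralizer of the flow, and reaching a prescribed family of orbits by ergodic theory, are ideas used in [K]. Following one invariant torus after another is also the plan of [CWZ]. Lemma 3 is the usual shadowing argument of hyperbolic dynamics. The last step resembles the Khintchine-type construction of Agin and Weiss [AW] for the Dirichlet spectrum.

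## 2. Notation and standard facts

Let $U=\{u(x)\}$. Let $P\subset G$ be the group of block lower triangular matrices and $Z\subset P$ the group of block diagonal matrices. Taking the block diagonal part is a homomorphism $\pi:P\to Z$. The group $Z$ commutes with $g_t$ and normalizes $U$. For $p\in P$,
$$g_tu(x)g_{-t}=u(e^{Nt}x),\qquad g_tpg_{-t}=\pi(p)+e^{-Nt}\bigl(p-\pi(p)\bigr).\tag{1}$$

A subset of $X$ is *bounded* if its closure is compact. By Mahler's criterion, this holds exactly when the nonzero vectors of its lattices stay away from $0$. For $y\in X$, let $\omega(y)$ be the set of limit points of $g_ty$ as $t\to+\infty$. Define the heights
$$M_\tau(y)=\sup_{t>\tau}F(g_ty)\quad(-\infty\le\tau<\infty),\qquad M=M_{-\infty}.$$

We use three standard facts.

**(F1)** *If $y_k\to y$ in $X$, there are $u_k\to1$ in $U$ and $p_k\to1$ in $P$ with $u_ky_k=p_ky$ for large $k$. There are also such sequences with $u_ky=p_ky_k$.*

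Indeed, block Gaussian elimination writes any matrix near $1$ in either of the forms $u^{-1}p$ and $p^{-1}u$, with factors near $1$.

**(F2)** *If $c'<c$, there is a neighbourhood $Q$ of $1$ in $G$ with*
$$\sup\{F(gy):g\in Q,\ F(y)\le c'\}<c.$$

This holds because $F$ is continuous and $\{F\le c'\}$ is compact.

**(F3)** *For a dense set of $z\in X$, every point of $X$ is a limit point of $g_{-t}z$ as $t\to+\infty$.*

This holds for almost every $z$, because $g_t$ is ergodic for the $G$-invariant probability measure on $X$ [M].

## 3. The torus

This is the only section that uses $N\ge3$.

**Lemma 1.** *There are a connected closed group $D$ of positive diagonal matrices in $G$, containing every $g_t$, and a compact $D$-orbit $\mathcal O\subset X$, such that for every $y\in\mathcal O$:*

*(a) $\omega(y)=\mathcal O$;*

*(b) if all entries of $x$ are positive, then $Du(x)y$ is unbounded.*

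*Proof.* Take a totally real field of degree $N$ whose only proper subfield is $\mathbb Q$. For $N=3$, take $\mathbb Q(\cos\frac{2\pi}7)$. For general $N$, see the remark below. Embed its ring of integers in $\mathbb R^N$ by the $N$ real embeddings, and rescale to get a lattice $y_0\in X$.

Identify the group $\mathcal A$ of positive diagonal matrices in $G$ with $\mathbb R^{N-1}$ by taking logarithms. By Dirichlet's unit theorem, the totally positive units form a lattice $\Delta\subset\mathcal A$. It fixes every point of $\mathcal Ay_0$. Each $\eta\in\Delta\setminus\{1\}$ is irrational and so generates the field. Hence
$$\text{the diagonal entries }\eta_1,\dots,\eta_N\text{ of each }\eta\in\Delta\setminus\{1\}\text{ are distinct.}\tag{2}$$

Let $D$ be the smallest subspace of $\mathcal A$ that contains $\{g_t\}$ and is spanned by elements of $\Delta$. Put $\mathcal O=Dy_0$. By Kronecker's theorem, every forward orbit of $g_t$ in the torus $D/(D\cap\Delta)$ is dense. This gives (a).

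Since $N\ge3$, each $g_t$ has a repeated diagonal entry. By (2), the line $\{g_t\}$ meets $\Delta$ only in $1$. Therefore $D\cap\Delta$ has rank at least $2$.

For (b), let $Y$ be the closure of $Du(x)y$. Index the entries $x_{ij}$ by their positions in $u(x)$, so that $i\le m<j$. Conjugation by $a\in D$ multiplies $x_{ij}$ by $a_i/a_j$.

Pick $\eta\ne1$ in $D\cap\Delta$. By (2), exactly one pair $i\le m<j$ maximizes $\eta_i/\eta_j$. Fix this pair and write $e(s)=1+sE_{ij}$, where $E_{ij}$ is the matrix unit. Choose $t$ so that $b=g_t\eta$ has $b_i=b_j$. Conjugation by $b$ fixes $x_{ij}$ and contracts all other entries of $x$. Thus a subsequence of
$$b^ku(x)y=\bigl(b^ku(x)b^{-k}\bigr)\,b^ky$$
converges to a point $e(x_{ij})y'\in Y$ with $y'\in\mathcal O$.

Applying $\zeta\in D\cap\Delta$, which fixes $y'$, gives $e(x_{ij}\zeta_i/\zeta_j)y'\in Y$. The homomorphism $\zeta\mapsto\log(\zeta_i/\zeta_j)$ is injective by (2). Its image has rank at least $2$, so it is dense in $\mathbb R$. Hence
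$$e(s)y'\in Y\quad\text{for all }s>0.$$

A lattice meets every nonempty open cone. So there is a vector $v\in y'$ with $v_i<0<v_j$, and there is $\theta\in\Delta$ with $\theta_l<1$ for all $l\ne i$. For each $k$, choose $s_k>0$ so that the $i$th coordinate of $e(s_k)\theta^kv$ vanishes. Its other coordinates are $\theta_l^kv_l$, which tend to $0$. So the lattices $e(s_k)y'\in Y$ contain nonzero vectors tending to $0$, and $Y$ is unbounded. ∎

*Remark (needed only for $N>3$).* Such fields exist in every degree, by a standard construction. Take a monic $f_0\in\mathbb Z[\xi]$ of degree $N$ that is irreducible modulo $2$ and has irreducible factors of degrees $1$ and $N-1$ modulo $3$. For a large integer $L$, the polynomial $f_0+6L\prod_{l=1}^N(\xi-l)$ has $N$ real roots and the same reductions. Its Galois group is transitive and contains an $(N-1)$-cycle, so it is doubly transitive and hence primitive. Any root generates a suitable field.

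## 4. Tame lattices

Fix an open, relatively compact neighbourhood $B$ of $1$ in $Z$. Call a lattice *tame* if it has the form
$$y=po,\qquad o\in\mathcal O,\quad p\in P,\quad \pi(p)\in B.$$
The following properties are immediate from (1), Lemma 1(a) and the openness of $B$.

- If $y=po$ is tame, its forward orbit is bounded and $\omega(y)=h\mathcal O$, where $h=\pi(p)\in B$.
- If $y$ is tame, so is $g_ty$ for every $t\in\mathbb R$, and so is $p'y$ for every $p'\in P$ close enough to $1$.

**Lemma 2 (density).** *For every $y\in X$, the set $\{u\in U:uy\text{ is tame}\}$ is dense in $U$.*

*Proof.* Since $y$ is arbitrary, it suffices to find such $u$ arbitrarily near $1$.

The set of all $z$ with the property in (F3) is dense, and it is $U$-invariant by (1). Applying (F1) to a sequence in this set converging to some $o\in\mathcal O$, we find that it contains a tame lattice $z=po$.

Choose $t_k$ with $g_{-t_k}z\to y$. By (F1), there are $u_k\to1$ and $p_k\to1$ with
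$$u_ky=p_kg_{-t_k}z=(p_kg_{-t_k}pg_{t_k})\,g_{-t_k}o .$$
The matrix in parentheses has block diagonal part $\pi(p_k)\pi(p)$, which lies in $B$ for large $k$. So $u_ky$ is tame for large $k$. ∎

The next lemma redirects the orbit of $y$, at a late time, along the orbit of $w$.

**Lemma 3 (gluing).** *Let $y\in X$, let $w\in U\omega(y)$ be tame, and let $-\infty\le\tau<\infty$. Suppose that $M_\tau(y)<c$ and $M(w)<c$. Then there are $u_k\to1$ in $U$ and $t_k\to\infty$ such that*
$$u_ky\text{ is tame},\qquad M_\tau(u_ky)<c,\qquad g_{t_k}u_ky\to w.$$

*Proof.* There are $u\in U$ and $t_k\to\infty$ with $ug_{t_k}y\to w$. By (F1), we have $u(x_k)g_{t_k}y=p_kw$ with $x_k$ bounded and $p_k\to1$. Put $u_k=u(e^{-Nt_k}x_k)$. Then $u_k\to1$ and $g_{t_k}u_ky=p_kw\to w$. In particular, $u_ky$ is tame for large $k$.

Writing $s=t-t_k$, we have two expressions for the new orbit:
$$g_tu_ky\;=\;u(e^{Ns}x_k)\cdot g_ty\;=\;(g_sp_kg_{-s})\cdot g_sw .$$
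Take $Q$ from (F2) with $c'=\max\{M_\tau(y),M(w)\}$. Fix $r$ so that $u(e^{Ns}x_k)\in Q$ for all $s\le-r$ and all $k$. By (1), once $k$ is large, $g_sp_kg_{-s}\in Q$ for all $s\ge-r$. For such $k$, we get $g_tu_ky\in Q\cdot\{F\le c'\}$ for every $t>\tau$. Hence $M_\tau(u_ky)<c$. ∎

## 5. The heights of excursions have no gaps

We first define $T$. Fix $o\in\mathcal O$ and let $C=\overline B\cdot\overline B$, a compact subset of $Z$ containing $B$.

Let $h\in C$. Since $h$ normalizes $U$, Lemma 2 applied to $ho$ gives a matrix $x$ with positive entries such that $hu(x)o$ is tame. The full orbit of $u(x)o$ is bounded: forwards because $hu(x)o$ is tame, and backwards by (1) and the compactness of $\mathcal O$.

The same $x$ works for all elements of $Z$ near $h$. So finitely many matrices $x$ suffice for all $h\in C$. Let $K$ be a compact set containing $\mathcal O$ and the full orbits of these finitely many lattices $u(x)o$. Put
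$$T=\max_{CK}F .$$
Then, for every $h\in C$, we have $F\le T$ on $h\mathcal O$, and there is a tame lattice
$$w_h=hu(x_h)o\in Uh\mathcal O\quad\text{with}\quad M(w_h)\le T,\tag{3}$$
where $x_h$ has positive entries.

**Lemma 4.** *Let $h\in B$ and $c>T$, and put*
$$W=\{w\in Uh\mathcal O:\ w\text{ is tame and }M(w)<c\}.$$
*Then $\sup_WM=c$.*

*Proof.* By (3), $w_h\in W$. Suppose that $c'=\sup_WM<c$, and take $Q$ from (F2). The group $D'=hDh^{-1}\subset Z$ preserves $Uh\mathcal O$.

Let $a\in D'\cap Q\cap B$ and $w\in W$. Since $a$ commutes with $g_t$, (F2) gives $M(aw)<c$. Also $\omega(aw)=a\,\omega(w)=h'\mathcal O$ for some $h'\in B\cdot B\subset C$. Apply Lemma 3 to $aw$ and $w_{h'}$, with $\tau=-\infty$. It gives $u_k\to1$ with $u_kaw\in W$. Hence $aw\in\overline W$.

Thus $a\overline W\subset\overline W$ for all $a$ in a neighbourhood of $1$ in $D'$. Since $D'$ is connected, this holds for all $a\in D'$. Therefore
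$$hDu(x_h)o=D'w_h\subset\overline W\subset\{F\le c\}.$$
The last set is compact, which contradicts Lemma 1(b). ∎

## 6. Proof of Theorem 2

Fix $c>T$, a lattice $\Lambda$ and a nonempty open set $V$ of matrices. Write $\Lambda_x=u(x)\Lambda$. Every tame lattice $y$ has $\limsup_{t\to\infty}F(g_ty)\le T$. So, by Lemma 2, we can fix $\tau\in\mathbb R$ for which
$$E=\{x\in V:\ \Lambda_x\text{ is tame and }M_\tau(\Lambda_x)<c\}$$
is nonempty. By continuity of $F$, we have $M_\tau(\Lambda_x)\le c$ for all $x\in\overline E$.

For $j\ge1$, the set
$$R_j=\{x\in\overline E:\ F(g_t\Lambda_x)>c-1/j\text{ for some }t>j\}$$
is open in $\overline E$. We claim that it is dense.

Let $x\in E$ and write $\omega(\Lambda_x)=h\mathcal O$ with $h\in B$. Lemma 4 gives a tame $w\in Uh\mathcal O$ and a time $s$ with
$$c-1/j<F(g_sw)\le M(w)<c.$$
Lemma 3 then gives points $x_k\in E$ with $x_k\to x$, and times $t_k\to\infty$ with $g_{t_k+s}\Lambda_{x_k}\to g_sw$. So $x_k\in R_j$ for large $k$, which proves the claim.

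By Baire's theorem, $R=\bigcap_jR_j$ is a dense $G_\delta$ subset of $\overline E$. Every $x\in R$ satisfies $\limsup_{t\to\infty}F(g_t\Lambda_x)=c$.

Finally, $R$ and $E$ are disjoint, because $c>T$. Both are dense in $\overline E$, so $\overline E$ has no isolated points and its countable subsets are meagre. The set $R\cap V$ is residual in the nonempty relatively open set $\overline E\cap V$. It is therefore uncountable. ∎

## 7. Proof of Theorem 1

This is Dani's correspondence [D], whose proof we include. Give $\mathbb R^m\times\mathbb R^n$ the maximum of the two norms. Let $\operatorname{sys}(y)$ be the length of a shortest nonzero vector of $y$. By Mahler's criterion, the positive continuous function $F=1/\operatorname{sys}$ is proper.

Let $T>0$ be given by Theorem 2 for this $F$. For each $\delta\in(0,1/T)$, every nonempty open set contains uncountably many $x$ with
$$\liminf_{t\to\infty}\operatorname{sys}(g_tu(x)\mathbb Z^N)=\delta .$$
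We show that each such $x$ has $\lambda(x)=\delta^N$.

The vectors of $u(x)\mathbb Z^N$ are $v=(xq-p,q)$ with $p\in\mathbb Z^m$ and $q\in\mathbb Z^n$. For $q\ne0$ we have $xq\notin\mathbb Z^m$, since otherwise $g_tv\to0$ for some $v\neq0$. Moreover,
$$\|g_tv\|^N=\max\{e^{nt}\|xq-p\|,\ e^{-mt}\|q\|\}^{m+n}\ \ge\ \|xq-p\|^m\|q\|^n,\tag{4}$$
with equality when $e^{Nt}=\|q\|/\|xq-p\|$.

If $\|q\|\to\infty$ and $p$ is nearest to $xq$, the time of equality tends to infinity. Hence $\delta^N\le\lambda(x)$.

Conversely, choose $t_k\to\infty$ and nonzero lattice vectors $v_k=(xq_k-p_k,q_k)$ with $\|g_{t_k}v_k\|\to\delta$. Then $xq_k-p_k\to0$. Since $v_k\ne0$, and $xq\notin\mathbb Z^m$ for $q\ne0$, this forces $\|q_k\|\to\infty$. Now (4) gives $\lambda(x)\le\delta^N$.

This proves the first assertion, with $\lambda_0=T^{-N}$. For the second, take $(m,n)=(2,1)$, the absolute value on $\mathbb R$, and $\rho_0=\sqrt{\lambda_0}$. The lower limit in the statement is $\sqrt{\lambda(x)}$, and $\lambda(x)>0$ implies $x\notin\mathbb Q^2$. ∎

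The value $\rho=0$ is also attained, by $x=(\sqrt2,0)$. The proof gives no numerical value for $\rho_0$, and it does not describe the spectrum outside the ray.

## References

[AW] A. Agin and B. Weiss, *The Dirichlet spectrum*, arXiv:2412.05858.

[A] R. K. Akhunzhanov, *Vectors of a given Diophantine type. II*, Sb. Math. 204 (2013), 463–484.

[AM] R. K. Akhunzhanov and N. G. Moshchevitin, *Vectors of given Diophantine type*, Math. Notes 80 (2006), 318–328.

[CS] J. W. S. Cassels and H. P. F. Swinnerton-Dyer, *On the product of three homogeneous linear forms and indefinite ternary quadratic forms*, Philos. Trans. Roy. Soc. London Ser. A 248 (1955), 73–96.

[CWZ] Y. Cheung, Z. W. Wang and R. Zhang, *Existence of a Hall ray in higher dimensional Lagrange spectra*, arXiv:2609.23464.

[D] S. G. Dani, *Divergent trajectories of flows on homogeneous spaces and Diophantine approximation*, J. Reine Angew. Math. 359 (1985), 55–89.

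[H] M. Hall, Jr., *On the sum and product of continued fractions*, Ann. of Math. (2) 48 (1947), 966–993.

[K] D. Kleinbock, *Density of the multidimensional Lagrange spectrum*, arXiv:2608.30735.

[LW] E. Lindenstrauss and B. Weiss, *On sets invariant under the action of the diagonal group*, Ergodic Theory Dynam. Systems 21 (2001), 1481–1500.

[M] C. C. Moore, *Ergodicity of flows on homogeneous spaces*, Amer. J. Math. 88 (1966), 154–178.

[W] B. Ward, *Distribution of points near the origin in the $d$-dimensional Lagrange spectrum*, arXiv:2609.05311.
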